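\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{amsthm}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}

\newcommand{\M}{\mathfrak{M}}
\newcommand{\N}{\mathfrak{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\app}{\rightsquigarrow}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\labelenumi}{(\alph{enumi})}

\title[The single generator problem]{An affirmative solution of\\ the single generator problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every countably generated invariant subspace of a weak*-Dirichlet algebra is generated by one bounded function. In particular, on an almost periodic flow all invariant subspaces, $H^2_0$ among them, are singly generated. This answers Helson's problem and shows that the negative answer published in 2015 is incorrect. We also determine how close to one the modulus of a generator can be.
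\end{abstract}

\maketitle

\section{Introduction}

By the theorems of Beurling and Wiener, each invariant subspace on the unit circle $\T$ is generated by one function. Helson asked whether this persists on compact groups with ordered duals. We prove that it does, and that the group structure is not needed.

Let $\Gamma$ be a countable dense subgroup of $\mathbb{R}$, and let $K$ be the dual of the discrete group $\Gamma$, with Haar probability measure $\sigma$ and characters $\chi_\lambda$, $\lambda\in\Gamma$. The space $H^p(\sigma)$ consists of the functions in $L^p(\sigma)$ with no negative frequencies, and $H^p_0(\sigma)$ of those which also have mean zero.

More generally, let $(X,m)$ be a probability space. By a \textit{weak*-Dirichlet algebra} we mean a weak*-closed unital subalgebra $A$ of $L^\infty=L^\infty(m)$ such that $m$ is multiplicative on $A$ and $A+\overline{A}$ is weak*-dense in $L^\infty$. The algebra $H^\infty(\sigma)$ is an example. We write $[S]$ for the closed linear span of a set $S$ in $L^2$, and put $H^2=[A]$ and $H^2_0=[A_0]$, where $A_0$ is the set of functions in $A$ with mean zero. A closed subspace $\M$ of $L^p$ (weak*-closed when $p=\infty$) is \textit{invariant} if $A\M\subset\M$. It is \textit{generated} by a set if it is the least invariant subspace containing that set. Thus $\phi$ in $L^2$ generates $\M[\phi]=[\phi A]$.

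The \textit{single generator problem} asks whether one function always suffices (see \cite[p.\,183]{HL}, \cite[\S 5.4]{H} and \cite[pp.\,138, 177]{G}). On $K$, two functions suffice \cite[\S 5.3, Theorem 33]{H}, and every simply invariant subspace can be approximated by singly generated ones \cite{T1}. Tanaka \cite{T2} found a class of ergodic flows on which $H^2_0$ has a single generator. Later he published a negative answer on $K$: the main theorem of \cite{T3} states that $H^2_0(\sigma)$ has no single generator. \textit{That statement is false.} Proposition \ref{p1} below gives a short direct construction of a generator, and \S 5\,(a) identifies the step of \cite{T3} that fails. Our main result is the full affirmative answer.

\begin{theo}\label{t1}
Let $A$ be a weak*-Dirichlet algebra. Every countably generated invariant subspace of $L^2(m)$ has a bounded single generator.
\end{theo}

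The countability hypothesis is obviously necessary, and it is automatic when $L^2(m)$ is separable.

\begin{cor}\label{c1}
Let $1\le p\le\infty$. Every invariant subspace of $L^p$ has a bounded single generator, both on a compact abelian group whose dual is countable and totally ordered (archimedean or not), and on an ergodic measure preserving flow on a standard probability space.
\end{cor}

A function of modulus one is called \textit{unitary}. If $\log|\phi|$ is integrable, then Szeg\"o's theorem gives $\M[\phi]=qH^2$ with $q$ unitary. For other subspaces, this turns out to be the only obstacle to keeping the modulus of a generator near one.

\begin{theo}\label{t2}
Suppose that $L^2(m)$ is separable. Let $\M\ne\{0\}$ be an invariant subspace of $L^2(m)$, not of the form $qH^2$ with $q$ unitary, such that $\{b\in L^\infty: b\M\subset\M\}=A$. Let $w$ be measurable with $0\le w\le1$. Then $\M$ has a single generator $\phi$ with $w\le|\phi|\le1$ if and only if $\int\log w\,dm=-\infty$.
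\end{theo}

Since $H^\infty(\sigma)$ is a maximal weak*-closed subalgebra of $L^\infty(\sigma)$ \cite{M2}, the condition on multipliers holds for every \textit{simply invariant} subspace of $L^2(\sigma)$, that is, whenever $\chi_\lambda\M\ne\M$ for $\lambda>0$. For example, $H^2_0(\sigma)$ has a generator whose modulus is one off any prescribed set of positive measure.

The consequences for cocycles are opposite to those stated in \cite[Corollary 3]{T3}. Let $e_t\in K$ be given by $e_t(\lambda)=e^{i\lambda t}$. A \textit{cocycle} is a unitary Borel function $U$ on $K\times\mathbb{R}$ with $U(x,s+t)=U(x,t)U(x+e_t,s)$. Two cocycles are \textit{cohomologous} if their quotient is $q(x)\overline{q(x+e_t)}$ with $q$ unitary, and those cohomologous to some $e^{iat}$ are \textit{trivial}. A cocycle is \textit{analytic}, \textit{Blaschke} or \textit{singular} if $U(x,\cdot)$ is, for almost every $x$, an inner function, a Blaschke product or a singular inner function of the upper half-plane. Each simply invariant $\M$ has a cocycle $U$, characterized as follows: $f\in L^2(\sigma)$ lies in $\bigcap_{\lambda<0}\chi_\lambda\M$ exactly when $t\mapsto U(x,t)f(x+e_t)$ lies in $H^2(dt/\pi(1+t^2))$ for almost every $x$. All cocycles arise in this way \cite[\S\S 2.3, 3.2]{H}.

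\begin{cor}\label{c2}
The following hold on $K$.
\begin{enumerate}
\item Every nontrivial cocycle is cohomologous to a singular cocycle.
\item For every analytic cocycle $U$ there is a $\phi$ in $H^\infty(\sigma)$ such that $U(x,\cdot)$ is the inner factor of $t\mapsto\phi(x+e_t)$ for almost every $x$. In particular, the zeros of any Blaschke cocycle are exactly those of a function in $H^\infty(\sigma)$.
\item Every cocycle is cohomologous to the cocycle of $\M[w]$ for some bounded $w\ge0$.
\end{enumerate}
\end{cor}

Here is the idea of the proof. Let $q$ be unitary. By Runge's theorem, $q$ is close in measure to $e^{i\Im F}$ for an analytic $F$ whose real part is small in measure and is bounded by a constant $N$ depending only on the accuracy. We cannot use $e^{-F}$ to cancel $q$, because it is very large on a small set. So we take an analytic $C$ with positive real part and mean one, and form
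\[
G=(N+\Re F)\,C+i\Im F .
\]
Then $\Re G\ge0$, and $e^{-G}q$ is close to $e^{-NC}$. Moreover, $G$ is nearly analytic if $q$ varies slowly in comparison with $C$. Thus a slowly varying $q$ can be exchanged for the fixed function $e^{-NC}$, at the cost of an invertible factor bounded by one. The generator is the result of infinitely many such exchanges.

Section 2 contains the basic estimate and the case of $H^2_0(\sigma)$. In Section 3 we define slow variation in a general algebra and find a substitute for characters of small frequency. The theorems and corollaries are proved in Section 4, and Section 5 contains two remarks.

\section{Products of outer functions}

We use the following standard facts (see \cite{SW}, \cite[Chapter V]{G} and \cite{HR}).

First, $L^2=H^2_0\oplus\mathbb{C}\oplus\overline{H^2_0}$ and $A=H^2\cap L^\infty$. Hence each real $u$ in $L^2$ has a unique real \textit{conjugate} $\tilde u$ of mean zero with $u+i\tilde u\in H^2$, and $\|\tilde u\|_2\le\|u\|_2$. It follows that
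\begin{equation}\label{conj}
\Big\|\Im G_j-\widetilde{\Re G_j}-\int\Im G_j\,dm\Big\|_2\to0
\quad\text{if }\operatorname{dist}_{L^2}(G_j,H^2)\to0 .
\end{equation}
Second, if $u$ is real and bounded, then $\exp(u+i\tilde u)$ belongs to the group $A^{-1}$ of invertible elements of $A$, and its mean is $\exp\int u\,dm$. We call it the \textit{outer function} with modulus $e^u$. Third, for $1\le p<\infty$ the map $\N\mapsto\N^\infty=\N\cap L^\infty$ is a bijection from the invariant subspaces of $L^p$ onto those of $L^\infty$, and $\N^\infty$ is dense in $\N$.

We write $\mu$ for normalized Lebesgue measure on $\T$, and often use
\begin{equation}\label{exp}
|e^{-z}-e^{-w}|\le\min(2,|z-w|),\qquad \Re z\ge0,\ \Re w\ge0 .
\end{equation}
The first lemma is a familiar consequence of Runge's theorem.

\begin{lem}\label{runge}
Let $\nu$ be a finite positive measure on a compact set $Y\subset\mathbb{C}$. Every $f$ in $C(Y)$ is the $\nu$-a.e.\ limit of a sequence of polynomials in $z$.
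\end{lem}

\begin{proof}
Take a fine square grid whose lines are $\nu$-null, and shrink its squares slightly. We get finitely many disjoint closed squares which carry almost all the mass of $\nu$, and on each of which $f$ is nearly constant. Their union has connected complement, so Runge's theorem gives polynomials tending to $f$ in measure. Now pass to a subsequence.
\end{proof}

For complex numbers $z$ and $w$, put
\[
\Delta(z,w)=\min(1,|\Re z|)+|e^{i\Im z}-w| .
\]
The point of the next estimate is that its right side involves neither $N$ nor $C$.

\begin{lem}\label{basic}
Let $R\ge0$ be bounded with mean one, and let $C=R+i\tilde R$. Let $F,q\in L^\infty$, let $N$ be a constant with $|\Re F|\le N$, and put
\begin{equation}\label{G}
G=NC+F+(C-1)\Re F .
\end{equation}
Then $0\le\Re G\le2NR$. For every measurable set $E$ and every $\beta\ge2$,
\[
\int_E|e^{-G}q-e^{-NC}|\,dm\le\frac4\beta+\beta\int_E\Delta(F,q)\,dm .
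\]
\end{lem}

\begin{proof}
We have $G=(N+\Re F)C+i\Im F$. This gives the bounds for $\Re G$ and, by \eqref{exp},
\[
|e^{-G}q-e^{-NC}|\le|q-e^{i\Im F}|+\min(2,|C|\,|\Re F|).
\]
The right side is at most $\beta\Delta(F,q)$ where $|C|\le\beta$, and at most $\Delta(F,q)+2$ everywhere. So it suffices to recall Kolmogorov's inequality $m(|C|>\beta)\le2/\beta$. To verify it, note that $e^{-tC}$ has mean $e^{-t}$, so that $(C+\beta)^{-1}=\int_0^\infty e^{-t(C+\beta)}dt$ has mean $(1+\beta)^{-1}$. Hence $\Re\,(C/(C+\beta))$ has mean $(1+\beta)^{-1}$. This function is nonnegative, and it is at least $1/2$ where $|C|\ge\beta$.
\end{proof}

\begin{lem}\label{tel}
Let $g_n\in A^{-1}$ and $y_n\in L^\infty$ have modulus at most one, and suppose that $\sum\|g_ny_{n+1}-y_n\|_1<\infty$. Then $\phi=\lim g_1\cdots g_{n-1}y_n$ exists in $L^2$. The functions $\psi_n=\phi/(g_1\cdots g_{n-1})$ lie in $\phi A$ and satisfy $|\psi_n|\le1$ and $\|\psi_n-y_n\|_2\to0$.
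\end{lem}

\begin{proof}
For fixed $n$, the sequence $g_n\cdots g_{k-1}y_k$ is Cauchy in $L^1$. Its limit $\psi_n$ satisfies $|\psi_n|\le1$, $\psi_n=g_n\psi_{n+1}$ and
$\|\psi_n-y_n\|_1\le\sum_{k\ge n}\|g_ky_{k+1}-y_k\|_1$.
For uniformly bounded sequences, convergence in $L^1$ implies convergence in $L^2$. Put $\phi=\psi_1$.
\end{proof}

We can already settle the original case of the problem.

\begin{prop}\label{p1}
The space $H^2_0(\sigma)$ has a bounded single generator.
\end{prop}

\begin{proof}
We begin on the circle. Approximating a branch of $\log w$ on a long closed arc by Runge's theorem, we find polynomials $p_n$ with
\[
\int_\T\Delta(p_n(w),w)\,d\mu(w)<4^{-n},\qquad n\ge1 .
\]
Put $N_n=n+\max_\T|p_n|$ and $\kappa_r(z)=(1+rz)/(1-rz)$ for $0<r<1$. As $r\to1$, $\exp(-N_n\kappa_r)$ converges boundedly and a.e.\ to an inner function whose value at the origin is $e^{-N_n}<1/2$. This inner function carries $\mu$ to the harmonic measure of the point $e^{-N_n}$, which is at most $3\mu$. So we can choose $r_n<1$ such that the disc algebra functions $S_n=\exp(-N_n\kappa_{r_n})$ satisfy
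\[
\int_\T(1-|S_n|^2)\,d\mu<\frac1n,\qquad
\int_\T\Delta(p_n\circ S_{n+1},S_{n+1})\,d\mu<3\cdot4^{-n}
\]
for all $n$. Approximating $p_n\circ S_{n+1}$ and $S_n$ uniformly, we obtain polynomials $P_n$ and $T_n$ such that, on $\T$,
\[
|P_n|\le N_n,\qquad \int_\T\Delta(P_n,S_{n+1})\,d\mu<3\cdot4^{-n},\qquad |T_n-S_n|\le\frac1n .
\]

Since $\Gamma$ is dense, it contains positive numbers $\gamma_n$ with
\[
\gamma_{n+1}\deg P_n<\gamma_n,\qquad \gamma_n\deg T_n<1/n .
\]
Put $C_n=\kappa_{r_n}(\chi_{\gamma_n})$, $F_n=P_n(\chi_{\gamma_{n+1}})$ and $\zeta_n=e^{-N_nC_n}=S_n(\chi_{\gamma_n})$. Define $G_n$ from $N_n$, $C_n$ and $F_n$ by \eqref{G}. The frequencies of $C_n-1$ are at least $\gamma_n$, and those of $\Re F_n$ exceed $-\gamma_n$. Hence $G_n$ is a continuous function in $A=H^\infty(\sigma)$, and $g_n=e^{-G_n}$ lies in $A^{-1}$. Each $\chi_{\gamma_n}$ carries $\sigma$ to $\mu$, so Lemma \ref{basic} with $\beta=2^n$ gives
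\[
|g_n|\le1,\qquad\|g_n\zeta_{n+1}-\zeta_n\|_1\le7\cdot2^{-n}.
\]

Let $\phi$ and $\psi_n$ be given by Lemma \ref{tel} with $y_n=\zeta_n$. The mean of $g_1\cdots g_{n-1}\zeta_n$ has modulus at most $e^{-N_n}$, so $\phi$ lies in $H^\infty_0(\sigma)$. Fix $\lambda>0$ in $\Gamma$. For $n>1/\lambda$, the trigonometric polynomial $a_n=\chi_\lambda\overline{T_n(\chi_{\gamma_n})}$ lies in $A$. Therefore $a_n\psi_n\in\phi A$, and
\[
\|a_n\psi_n-\chi_\lambda\|_2\le\frac1n+\|\psi_n-\zeta_n\|_2+\big\|1-|\zeta_n|^2\big\|_2\to0 .
\]
Thus $\M[\phi]=H^2_0(\sigma)$.
\end{proof}

\section{Slow sequences and approximate generators}

For an invariant subspace $\N$ of $L^2$, let $\N'$ be the set of $g$ in $L^2$ with $\int fg\,dm=0$ for all $f$ in $\N$. Then $\N'$ is invariant and $\N''=\N$. To an invariant subspace $\M$ we attach
\[
J=[\,fg: f\in\M^\infty,\ g\in(\M')^\infty\,],\qquad I=J^\infty .
\]
Each product $fg$ annihilates $A$. So $J$ is an invariant subspace of $H^2_0$, and $I$ is an ideal of $A$ which is dense in $J$.

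\textit{Throughout this section we assume that $L^2$ is separable and that}
\begin{equation}\label{cont}
\M=[I\M]\ne\{0\}.
\end{equation}
Approximating $f$ in a product $fg$ by means of \eqref{cont}, we see that $J=[hh':h,h'\in I]$. Fix sequences $(f_l)$ and $(h_l)$ which are $L^2$-dense in the unit balls of $\M^\infty$ and $I$, respectively, and let $E=\bigcup_l\{f_l\ne0\}$. All functions in $\M$ and in $J$ vanish off $E$.

A sequence $(u_j)$ in $L^\infty$ is \textit{tame} if it is bounded in $L^p$ for every finite $p$. Let $d(u,\N)=\inf\{\|u-f\|_1:f\in\N\}$. We write $u_j\app\N$ if $(u_j)$ is tame and $d(u_j,\N)\to0$.

\begin{lem}\label{tame}
Let $\N$ be an invariant subspace of $L^2$.
\begin{enumerate}
\item If $u_j\app\N$, there are $u_j^*$ in $\N$ with $|u_j^*|\le\max(1,|u_j|)$ and $\|u_j-u_j^*\|_p\to0$ for every finite $p$.
\item If $u_j\app\N$ and $v_j\app H^2$, then $u_jv_j\app\N$.
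\item If $(u_j)$ is tame, the functions $h$ in $L^2$ with $d(u_jh,\N)\to0$ form a closed subspace.
\end{enumerate}
\end{lem}

\begin{proof}
For (a) we use the usual truncation by outer functions. Choose $b_j$ in $\N^\infty$ with $\|b_j-u_j\|_1\to0$, and let $w_j=\log^+(|b_j|/\max(1,|u_j|))$. Then $w_j\le\log(1+|b_j-u_j|)\le|b_j-u_j|^{1/2}$, so $w_j+i\tilde w_j\to0$ in $L^2$. Put $u_j^*=b_j\exp(-w_j-i\tilde w_j)$. It has the required bound, and $u_j^*-u_j\to0$ in $L^1$ by \eqref{exp}. Since this difference is tame, it tends to zero in every $L^p$, $p<\infty$. For (b), note that $u_j^*v_j^*\in\N$. Part (c) follows from the Schwarz inequality.
\end{proof}

A tame sequence $(u_j)$ is \textit{slow} if $u_jh\app J$ and $\bar u_jh\app J$ for all $h$ in $I$. By Lemma \ref{tame}(c), this is equivalent to $s(u_j)\to0$, where
\[
s(u)=\sum_{l\ge1}2^{-l}\{d(uh_l,J)+d(\bar uh_l,J)\}.
\]
The functional $s$ is subadditive, and $s(u)\le2\|u\|_1$. When $\M=H^2_0(\sigma)$, the model of a slow sequence is $(\chi_{\gamma_j})$ with $\gamma_j\to0$.

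\begin{lem}\label{slow}
The slow sequences form a self-adjoint algebra containing all bounded sequences of constants. Moreover, if $(u_j)$ is slow, the following hold.
\begin{enumerate}
\item If all $u_j$ take values in a compact set $Y$ and $\Phi\in C(Y)$, then $(\Phi(u_j))$ is slow.
\item If $u_j\ge0$, $\sup_j\int e^{u_j/2}dm<\infty$ and $\eta>0$, then $((u_j+\eta)^{-1})$ is slow.
\item If the $u_j$ are real and uniformly bounded, then $(\exp(u_j+i\tilde u_j))$ is slow.
\item If the $u_j$ are uniformly bounded, then $\operatorname{dist}_{L^2}(u_jh,J)\to0$ for every $h$ in $J$.
\end{enumerate}
\end{lem}

\begin{proof}
In the first assertion only products need comment. If $(u_j)$ and $(v_j)$ are slow and $h,h'\in I$, then $u_jv_jhh'=(u_jh)(v_jh')\app J$, and likewise for $\overline{u_jv_j}$. The products $hh'$ span a dense subspace of $J$, so Lemma \ref{tame}(c) applies.

Part (a) now follows from the Stone--Weierstrass theorem. For (b), the functions $t^ne^{-t/2}$ span a dense subspace of $C_0([0,\infty))$, because the Laplace transform of a measure annihilating them has a zero of infinite order at $1/2$. Hence for each $\epsilon>0$ there is a polynomial $P$ with $|P(t)-(t+\eta)^{-1}|\le\epsilon e^{t/2}$ for $t\ge0$. Since $(P(u_j))$ is slow, $\limsup s((u_j+\eta)^{-1})\le2\epsilon\sup_j\int e^{u_j/2}dm$.

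For (c), let $o_j=\exp(u_j+i\tilde u_j)$ and $h\in I$. Then $o_jh\in J$, and $\bar o_jh=(e^{2u_j}h)\,o_j^{-1}\app J$ by (a). Part (d) holds for $h$ in $I$ by Lemma \ref{tame}(a), and extends to $J$ by density.
\end{proof}

For $|u|\le1$, and for $Q$ in $\M$ with $|Q|\le1$, define
\begin{align*}
\omega(u)&=s(u)+\int_E(1-|u|^2)\,dm,\\
\alpha(Q)&=\sum_{l\ge1}2^{-l}d(\overline{Q}f_l,J)+\int_E(1-|Q|^2)\,dm .
\end{align*}
Note that $|\omega(u)-\omega(v)|\le4\|u-v\|_1$. A sequence $(Q_j)$ in the unit ball of $\M^\infty$ is an \textit{approximate generator} if $\alpha(Q_j)\to0$. Equivalently, $|Q_j|\to1$ in measure on $E$, and $\overline{Q}_jf\app J$ for all $f$ in $\M^\infty$.

\begin{lem}\label{exist}
An approximate generator exists.
\end{lem}

\begin{proof}
We start with the vector form of the Helson--Lowdenslager projection argument \cite{HL}. Fix $k$, put $\delta=k^{-2}$, and define $T:(H^2)^k\to(L^2)^{k+1}$ by
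\[
T(a_1,\dots,a_k)=\Big(\sum_{l\le k}f_la_l,\ \delta a_1,\dots,\delta a_k\Big).
\]
Since $T$ is bounded below, $T(H^2)^k\ominus T(H^2_0)^k$ has dimension $k$. Let $\xi_i=(\xi_{i0},\dots,\xi_{ik})$, $1\le i\le k$, be an orthonormal basis for it. Note that $\xi_{i0}\in\M$. The pointwise inner product $\langle\xi_i,\xi_l\rangle$ annihilates $A_0+\overline{A_0}$, so it is constant. Hence, at almost every point, the $\xi_i$ form an orthonormal basis of the hyperplane of $\mathbb{C}^{k+1}$ orthogonal to $(\delta,-\bar f_1,\dots,-\bar f_k)$. Projecting $(1,0,\dots,0)$ on this hyperplane, we get
\[
v_k:=\sum_{i\le k}|\xi_{i0}|^2=1-\frac{\delta^2}{\delta^2+\sum_{l\le k}|f_l|^2}.
\]
So $v_k\le1$, and the sets $E_k=\{v_k\ge1/2\}$ satisfy $m(E\setminus E_k)\to0$. Let $\varepsilon_l$ be the $l$-th coordinate vector. The function $\langle T\varepsilon_l,\xi_i\rangle=f_l\bar\xi_{i0}+\delta\bar\xi_{il}$ annihilates $A_0$, so it lies in $H^2$. Therefore
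\begin{equation}\label{near}
d(\bar\xi_{i0}f_l,H^2)\le k^{-2},\qquad 1\le i,l\le k .
\end{equation}

Next let $y_k=\sum_{i\le k}c_i\xi_{i0}$, where the $c_i$ are independent standard complex Gaussian variables. At each point, $y_k$ is a complex Gaussian variable of variance $v_k$. Hence the three terms of
\[
\int e^{|y_k|^2/2}\,dm+\int_{E_k}\frac{dm}{|y_k|}+\frac1k\sum_{i\le k}|c_i|
\]
have expectations at most $2$, $\sqrt{2\pi}$ and $1$. Fix values of the $c_i$ for which the sum is at most $6$. Then $(y_k)$ is a tame sequence in $\M^\infty$. By \eqref{near}, $d(\bar y_kf_l,H^2)\le6/k$ for $l\le k$, so $\bar y_kf\app H^2$ for every $f$ in $\M^\infty$. If also $g\in(\M')^\infty$, then $y_kg\in J$, and so
\[
|y_k|^2fg=(y_kg)(\bar y_kf)\app J .
\]
By Lemma \ref{tame}(c), $(|y_k|^2)$ is slow.

Finally, fix $\eta>0$, let $o_k$ be the outer function with $|o_k|^2=|y_k|^2+\eta$, and put $Q_k=y_k/o_k$. Then $Q_k\in\M$ and $|Q_k|\le1$. For $f$ in $\M^\infty$ and $h$ in $I$, Lemmas \ref{slow}(b) and \ref{tame}(b) give
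\[
\overline{Q}_kfh=\frac{h}{|y_k|^2+\eta}\cdot o_k\cdot\bar y_kf\app J .
\]
By \eqref{cont} and Lemma \ref{tame}(c), $\overline{Q}_kf\app J$ for all $f$ in $\M^\infty$. Moreover,
\[
1-|Q_k|^2=\frac{\eta}{|y_k|^2+\eta}\le\frac{\sqrt\eta}{2|y_k|}.
\]
Thus $\limsup\alpha(Q_k)\le3\sqrt\eta$. As $\eta$ is arbitrary, the infimum of $\alpha$ is zero.
\end{proof}

\begin{lem}\label{prop}
Let $(Q_j)$ and $(Q_j')$ be approximate generators. Let $\zeta_j\in A$ satisfy $|\zeta_j|\le1$ and $\omega(\zeta_j)\to0$.
\begin{enumerate}
\item If $\N$ is invariant and $Q_j\app\N$, then $\M\subset\N$.
\item $\omega(\zeta_jQ_j'\overline{Q}_j)\to0$.
\item $(\zeta_jQ_j)$ is an approximate generator.
\end{enumerate}
\end{lem}

\begin{proof}
Let $f\in\M^\infty$, $g\in(\M')^\infty$ and $h\in I$. For (a), we have $Q_j(\overline{Q}_jf)\app\N$, while $|Q_j|^2f\to f$ in $L^2$. So $f\in\N$ by Lemma \ref{tame}(a).

In (b) and (c) the moduli clearly tend to one in measure on $E$. We have $Q_j'\overline{Q}_jfg=(Q_j'g)(\overline{Q}_jf)\app J$, and the same holds with $Q_j$ and $Q_j'$ interchanged. So $(Q_j'\overline{Q}_j)$ is slow, which gives (b). Part (c) follows from $\overline{\zeta_jQ_j}fh=(\bar\zeta_jh)(\overline{Q}_jf)\app J$ and \eqref{cont}.
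\end{proof}

Let $\mathcal{C}$ be the set of functions $C$ in $1+J$ whose real part is bounded and nonnegative. Each such $C$ has the form required in Lemma \ref{basic}. The second assertion of the next lemma is needed only for Theorem \ref{t2}.

\begin{lem}\label{reserve}
Given $N>0$ and $0<\delta\le1$, there is a $C$ in $\mathcal{C}$ with $\omega(e^{-NC})<\delta$. If $J=H^2_0$, $E=X$, and $\rho:X\to[0,\infty]$ has infinite integral, we may require in addition that $\Re C\le\rho$.
\end{lem}

\begin{proof}
Let $(Q_j)$ be an approximate generator. For each $j$ choose $l(j)\ge j$ with $d(\overline{Q}_{l(j)}Q_j,J)<1/j$. Lemmas \ref{tame}(a) and \ref{prop}(b) then give $\theta_j$ in $I$ with $|\theta_j|\le1$ and $\omega(\theta_j)\to0$. Since $\int_E\theta_j^n\,dm=0$ for $n\ge1$ and $|\theta_j|\to1$ in measure on $E$, the image of $m|_E$ under $\theta_j$ converges weakly to $m(E)\mu$.

Put $\eta=\delta/10$. Choose $\kappa$ in the disc algebra with $\kappa(0)=1$ and $\Re\kappa\ge0$, such that $\Re\kappa$ vanishes on $\T$ off an arc of measure $\eta$. Then $K_j=\kappa(\theta_j)$ lies in $\mathcal{C}$. By Lemma \ref{slow}(a),
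\[
\lim\omega(e^{-NK_j})=m(E)\int_\T(1-e^{-2N\Re\kappa})\,d\mu\le\eta .
\]
This proves the first assertion.

For the second, choose a bounded $b\ge0$ of mean one such that $2b\max\Re\kappa\le\rho$. Then $h=b+i\tilde b-1$ lies in $H^2_0=J$. Put $Z_j=K_j+h\Re K_j$. We have $\Re Z_j=b\Re K_j$, and $\operatorname{dist}_{L^2}(Z_j-1,H^2_0)\to0$ by Lemma \ref{slow}(d). In particular $\int Z_j\,dm\to1$. For large $j$ put
\[
R_j=\frac{\Re Z_j}{\int\Re Z_j\,dm},\qquad C_j=R_j+i\tilde R_j .
\]
Then $C_j\in\mathcal{C}$, eventually $R_j\le\rho$, and $\|C_j-Z_j\|_2\to0$ by \eqref{conj}. For every $t>0$, \eqref{exp} gives
\[
\|e^{-NZ_j}-e^{-NK_j}\|_1\le2m(\Re K_j\ge t)+Nt\|h\|_1 ,
\]
and $\limsup m(\Re K_j\ge t)\le\eta$ by the weak convergence above. Hence $\limsup\|e^{-NC_j}-e^{-NK_j}\|_1\le2\eta$, and $\limsup\omega(e^{-NC_j})\le9\eta<\delta$.
\end{proof}

We come to the exchange described in Section 1. It is essential that $N$ is chosen before $C$ and $q$.

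\begin{lem}\label{absorb}
For each $0<\epsilon<1$ there is an $N=N(\epsilon)>0$ with the following property. For each $C$ in $\mathcal{C}$ there is a $\delta>0$ such that, whenever $|q|\le1$ and $\omega(q)<\delta$, some $g$ in $A^{-1}$ satisfies
\[
e^{-2N\Re C}\le|g|\le1,\qquad\int_E|gq-e^{-NC}|\,dm<\epsilon .
\]
\end{lem}

\begin{proof}
Put $\eta=\epsilon^2/32$. Choose a real continuous function $\Psi$ on the closed unit disc with $\int_\T|e^{i\Psi(w)}-w|\,d\mu(w)<\eta$. Apply Lemma \ref{runge} to the function $i\log|z|$ and to the image of $\mu\times\mu$ under $(w,w')\mapsto e^{\Psi(w)}w'$. By bounded convergence, we obtain a polynomial $p$ such that the continuous function
\[
\Theta(w)=\int_\T\Delta\big(p(e^{\Psi(w)}w'),w\big)\,d\mu(w'),\qquad|w|\le1,
\]
satisfies $\int_\T\Theta\,d\mu<\eta$. Let $N=1+\max\{|p(z)|:|z|\le e^{\max\Psi}\}$. This number depends only on $\epsilon$.

Fix $C$ in $\mathcal{C}$, and let $|q_j|\le1$ with $\omega(q_j)\to0$. It is enough to find a suitable $g_j$ for all large $j$. Since $|q_j|\to1$ in measure on $E$,
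\[
\int_\T\int_E\Theta(cq_j)\,dm\,d\mu(c)\longrightarrow m(E)\int_\T\Theta\,d\mu<\eta .
\]
So for large $j$ there is a $c_j=e^{it_j}$, $|t_j|\le\pi$, with $\int_E\Theta(c_jq_j)\,dm<\eta$. Let $o_j$ be the outer function with modulus $e^{\Psi(c_jq_j)}$. The mean over $c'\in\T$ of $\int_E\Delta(p(c'o_j),c_jq_j)\,dm$ equals $\int_E\Theta(c_jq_j)\,dm$. Hence, for some $c_j'$ in $\T$, the function $F_j=p(c_j'o_j)-it_j$ satisfies
\[
F_j\in A,\qquad|\Re F_j|\le N,\qquad\int_E\Delta(F_j,q_j)\,dm<\eta .
\]
By Lemma \ref{slow}, the sequences $(\Psi(c_jq_j))$, $(o_j)$ and $(\Re F_j)$ are slow.

Define $G_j$ from $N$, $C$ and $F_j$ by \eqref{G}. Lemma \ref{basic} with $\beta=8/\epsilon$ gives
\[
0\le\Re G_j\le2N\Re C,\qquad\int_E|e^{-G_j}q_j-e^{-NC}|\,dm\le\tfrac34\epsilon .
\]
Since $C-1\in J$, Lemma \ref{slow}(d) shows that $\operatorname{dist}_{L^2}(G_j,H^2)\to0$. Put
\[
g_j=\exp\Big(-\Re G_j-i\,\widetilde{\Re G_j}-i\int\Im G_j\,dm\Big).
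\]
Then $g_j\in A^{-1}$ and $|g_j|=e^{-\Re G_j}$, while $\|g_j-e^{-G_j}\|_2\to0$ by \eqref{conj}. So $g_j$ has the required properties for large $j$.
\end{proof}

\section{Existence of generators}

We first treat the subspaces of Section 3, whose notation we keep.

\begin{prop}\label{p2}
Suppose that $L^2$ is separable and that $\M$ satisfies \eqref{cont}. Then $\M$ has a single generator $\phi$ with $|\phi|\le1$. If $J=H^2_0$, $E=X$, and $\rho:X\to[0,\infty]$ has infinite integral, we may require in addition that $|\phi|\ge e^{-\rho}$.
\end{prop}

\begin{proof}
By Lemma \ref{prop}(b), for each $\delta>0$ there is a $\tau(\delta)>0$ such that
\begin{equation}\label{unif}
\omega(\zeta),\ \alpha(Q),\ \alpha(Q')<\tau(\delta)\quad\Longrightarrow\quad\omega(\zeta Q'\overline{Q})<\delta
\end{equation}
for $\zeta$ in the unit ball of $A$ and $Q,Q'$ in that of $\M^\infty$.

Put $N_n=N(2^{-n})$ and $\tau_0=1$. For $n=1,2,\dots$ make the following choices, in this order.
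\begin{itemize}
\item By Lemma \ref{reserve}, take $C_n$ in $\mathcal{C}$ such that $\zeta_n=e^{-N_nC_n}$ satisfies $\omega(\zeta_n)<\tau_{n-1}$.
\item Let $\delta_n$ be given by Lemma \ref{absorb} for $2^{-n}$ and $C_n$, and put $\tau_n=\min(\tau_{n-1}/2,\tau(\delta_n))$.
\item By Lemma \ref{exist}, take $Q_n$ with $\alpha(Q_n)<\tau_n$.
\end{itemize}
By \eqref{unif}, $q_n=\zeta_{n+1}Q_{n+1}\overline{Q}_n$ satisfies $\omega(q_n)<\delta_n$. So there are $g_n$ in $A^{-1}$ with
\[
e^{-2N_n\Re C_n}\le|g_n|\le1,\qquad\int_E|g_nq_n-\zeta_n|\,dm<2^{-n}.
\]
Let $y_n=\zeta_nQ_n$. Then
\[
g_ny_{n+1}-y_n=(g_nq_n-\zeta_n)Q_n+g_ny_{n+1}(1-|Q_n|^2).
\]
Both terms vanish off $E$, so $\|g_ny_{n+1}-y_n\|_1\le2^{-n}+\tau_n\le2^{1-n}$. Lemma \ref{tel} now gives a $\phi$ in $\M$ with $|\phi|\le1$ and $y_n\app\M[\phi]$. By Lemma \ref{prop}(c), $(y_n)$ is an approximate generator. Hence $\M[\phi]=\M$ by Lemma \ref{prop}(a).

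For the last assertion, choose $C_n$ with $\Re C_n\le2^{-n-1}\rho/N_n$, as Lemma \ref{reserve} permits. Then $|\phi|=|g_1\cdots g_{n-1}\psi_n|\ge e^{-\rho}|\psi_n|$, and $|\psi_n|\to1$ in measure.
\end{proof}

Now let $\M$ be any invariant subspace of $L^2$, and put
\[
B=\{b\in L^\infty:b\M\subset\M\},\qquad D=B\cap\overline{B}.
\]
Then $B$ is a weak*-closed algebra containing $A$, and $D=L^\infty(\mathcal{D})$ for some $\sigma$-field $\mathcal{D}$. The next lemma belongs to the structure theory of Nakazi \cite{N} and of Kallenborn and K\"onig \cite{KK}. We include a proof of the form we need.

\begin{lem}\label{wold}
With this notation, the following hold.
\begin{enumerate}
\item $B$ is the linear span of $DA$. If $u\in[D]$ is real, then $\tilde u\in[D]$. Moreover, $[B]=J\oplus[D]$.
\item There are $S$ in $\mathcal{D}$ and $q$ in $\M$ such that $|q|=1_S$, $1_S\M=[qB]$, and the invariant subspace $\M_1=(1-1_S)\M$ is either zero or satisfies \eqref{cont} with its own ideal $I_1$.
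\end{enumerate}
\end{lem}

\begin{proof}
(a) If $b$ is invertible in $B$ and $o$ is the outer function with modulus $|b|$, then $b/o$ is unitary and invertible in $B$, so it lies in $D$. Since invertible elements span $B$, the first claim follows. Apply this to $e^{tb}$, where $b=u+iv$ is any element of $B$ and $t$ is real. We find that $e^{it(v-\tilde u)}\in D$, and differentiating at $t=0$ gives $v-\tilde u\in[D]$. By continuity this holds for every $u+iv$ in $[B]$. So if $u\in[B]$ is real, then $\tilde u\in[D]$. The same fact, applied to $\tilde u$, gives $u\in[D]$. Hence $[B]\cap\overline{[B]}=[D]$.

Since $\M''=\M$, we have $B=(J')^\infty$. Thus $[B]=J'$, which is the orthogonal complement of $\overline{J}$. It contains $J$, and $[B]\ominus J=[B]\cap\overline{[B]}=[D]$.

(b) The space $W=\M\ominus[I\M]$ is invariant under the self-adjoint algebra $D$. Let $\mathbb{E}$ be the conditional expectation given $\mathcal{D}$. By (a), $\mathbb{E}$ vanishes on $I$, and $a-\mathbb{E}a\in I$ for every $a$ in $A$. If $y\in W$, then $|y|^2-\mathbb{E}|y|^2$ annihilates $I+D+\overline{I}$, which contains $A+\overline{A}$. So $|y|$ is $\mathcal{D}$-measurable. Hence $\lim y/(|y|+1/n)$ lies in $W$, and its modulus is the indicator function of the set $\{y\ne0\}\in\mathcal{D}$.

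Patching countably many such functions on disjoint sets of $\mathcal{D}$, we find a $q$ in $W$ with $|q|=1_S$, $S\in\mathcal{D}$, and $m(S)$ maximal. Every function in $W$ then vanishes off $S$. For $f$ in $\M$, the function $\bar qf$ annihilates $I$, so it lies in $J'=[B]$. Therefore $1_S\M=[qB]$. Finally, $\M_1\subset\M$ gives $\M_1'\supset\M'$, and so $I_1\supset(1-1_S)I$. Hence $[I_1\M_1]\supset(1-1_S)[I\M]=\M_1$.
\end{proof}

\medskip
\noindent
{\itshape Proof of Theorem \ref{t1}.\;}
Suppose first that $L^2$ is separable. Take $q$, $S$ and $\M_1$ from Lemma \ref{wold}. By Proposition \ref{p2}, $\M_1$ has a bounded generator $\phi_1$ (zero if $\M_1=\{0\}$). Put $\phi_0=q+\phi_1$. Since $1_S\in B$, we have $\M=[\phi_0B]$. It remains to replace $B$ by $A$.

Let $(S_l)$ be a sequence dense in the measure algebra of $\mathcal{D}$, and let $o_l$ be the outer function with $\log|o_l|=1_{S_l}$. By Lemma \ref{wold}(a), $o_l\in A\cap D$. Lemma \ref{runge}, applied to $\log|z|$ and the distribution of $o_l$, gives $a_{ln}$ in $A\cap D$ with $a_{ln}\to1_{S_l}$ a.e.\ as $n\to\infty$. The functions $M_l=\sup_n|a_{ln}|$ are $\mathcal{D}$-measurable and finite a.e. Choose $c_l>0$ with $m(c_lM_l>2^{-l})<2^{-l}$. Then $\sum c_lM_l$ converges a.e., and we put
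\[
k=\Big(1+\sum_lc_lM_l\Big)^{-1},\qquad\phi=k\phi_0 .
\]
Since $k\in D$, $\phi$ is a bounded element of $\M$. For each $l$, the sequence $\phi a_{ln}$ converges boundedly to $\phi1_{S_l}$. Hence $\M[\phi]$ contains $\phi D$. As $k>0$ a.e., it also contains $\phi_0b=\lim\phi b/(k+1/n)$ for every $b$ in $D$. By Lemma \ref{wold}(a) it contains $\phi_0B$. Thus $\M[\phi]=\M$.

In general, let $\mathcal{F}$ be a countable set generating $\M$, and let $\Sigma_1$ be the $\sigma$-field generated by $\mathcal{F}$. Let $\Sigma_{n+1}$ be generated by $\Sigma_n$ and the conjugates of a countable dense set of real functions in $L^2(\Sigma_n)$. Let $\Sigma$ be generated by all the $\Sigma_n$. Then $L^2(\Sigma)$ is separable, and its real part is stable under $u\mapsto\tilde u$. This operator is skew-adjoint, so it commutes with the conditional expectation given $\Sigma$. That expectation therefore maps $A$ onto $A_1=A\cap L^\infty(\Sigma)$. Since it is weak*-continuous, $A_1$ is a weak*-Dirichlet algebra in $L^\infty(\Sigma)$. By the separable case, $[\mathcal{F}A_1]=[\phi A_1]$ for some bounded $\phi$, and then $\M=[\mathcal{F}A]=[\phi A]$.
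\hfill$\square$

\medskip
\noindent
{\itshape Proof of Theorem \ref{t2}.\;}
If $\log w$ is integrable and $w\le|\phi|\le1$, then $\M[\phi]=qH^2$ with $q$ unitary, so $\phi$ does not generate $\M$. Conversely, suppose that $\int\log w\,dm=-\infty$. Since $B=A$, we have $D=\mathbb{C}$, and $J=H^2_0$ by Lemma \ref{wold}(a). The set $S$ of Lemma \ref{wold}(b) has measure zero or one, and the second case would give $\M=qH^2$. So $\M$ satisfies \eqref{cont}. Also $1_E\in D$, whence $E=X$. Apply Proposition \ref{p2} with $\rho=-\log w$.
\hfill$\square$

\medskip
\noindent
{\itshape Proof of Corollary \ref{c1}.\;}
In both settings $L^2$ is separable and $H^\infty$ is a weak*-Dirichlet algebra (for flows, see \cite[Theorem I]{M1}). Let $\N$ be invariant in $L^p$, and let $\phi$ be a bounded generator of $[\N^\infty]$. The weak*-closure of $\phi A$ and the space $\N^\infty$ have the same closure in $L^2$, so they coincide. Hence $\phi$ generates $\N$.
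\hfill$\square$

\medskip
\noindent
{\itshape Proof of Corollary \ref{c2}.\;}
(a) Helson and Tanaka \cite{HT} proved that a simply invariant subspace with nontrivial cocycle is singly generated if and only if that cocycle is cohomologous to a singular one. Now use Theorem \ref{t1}.

(b) Let $\M$ have the cocycle $\overline{U}$, and let $\phi$ be a bounded generator of $[\chi_\lambda\M:\lambda>0]$. For any generator of this space, $t\mapsto\overline{U(x,t)}\phi(x+e_t)$ is outer for almost every $x$. This is \cite[Lemma 1]{T3}, which rests only on \cite[\S 3.2]{H} and is not affected by the error discussed below. So almost every $t\mapsto\phi(x+e_t)$ is a bounded analytic function with inner factor $U(x,\cdot)$, and $\phi\in H^\infty(\sigma)$.

(c) Let $\M$ have the given cocycle, and write a bounded generator of $\M$ as $qw$, with $q$ unitary and $w\ge0$. Then $\M=q\,\M[w]$, so the two cocycles are cohomologous.
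\hfill$\square$

\section{Remarks}

(a)\quad The main theorem of \cite{T3} is deduced from Lemma 7 of that paper, and the last step in the proof of that lemma is not valid. In the notation used there, a subsequence $G_k^x(t)=g_k(x+e_t)$ converges to
\[
e^{i\alpha\beta}e^{i\alpha t}h_\alpha(x+e_t),\qquad h_\alpha=\overline{\chi_\alpha}\,g .
\]
The point $x=y+e_s$, with $\chi_\alpha(y)=1$, is then moved along its orbit while $\beta$ is held fixed. The conclusion drawn is that $G_k^y(s)$ tends to $e^{i\alpha\beta}h_\alpha(y+e_s)$, which is not outer. But $\beta$ depends on $x$. The identity $G_k^{y+e_s}(t)=G_k^y(s+t)$ forces
\[
\beta(y+e_s)\equiv\beta(y)+s\pmod{2\pi/\alpha}.
\]
The limit of $G_k^y(s)$ is therefore $e^{i\alpha\beta(y)}g(y+e_s)$. This function is outer, and no contradiction arises. By Theorem \ref{t1}, the subspaces without a single generator asserted in Corollaries 1 and 2 and Proposition 2 of \cite{T3} do not exist.

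\medskip
(b)\quad Let $\Gamma$ be any nontrivial totally ordered abelian group, possibly uncountable. Then $H^2_0$ on the dual group is singly generated if and only if there is a countable set $\Lambda$ of positive elements such that each positive element of $\Gamma$ dominates a member of $\Lambda$. Indeed, given $\Lambda$, the characters $\chi_\lambda$, $\lambda\in\Lambda$, generate $H^2_0$, and Theorem \ref{t1} applies. Conversely, the frequencies of a generator form such a set. The condition holds for every nontrivial subgroup of $\mathbb{R}$, so the Bohr group is covered. It fails for the lexicographically ordered direct sum of copies of $\mathbb{Z}$ indexed by the countable ordinals. Thus the hypothesis of Theorem \ref{t1} cannot be omitted.

\end{document}
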